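\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\II}{\mathrm{II}}
\newcommand{\PU}{\mathsf{PU}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\grad}{\mathrm{grad}}

\title[Anosov representations of K\"ahler groups]{Anosov representations of K\"ahler groups of Mostow--Siu type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every odd $n\ge 5$, we construct a faithful Anosov representation into $\PU(2,4)$ of the quotient of the mapping class group of the five-punctured sphere by the $n$th powers of Dehn twists. In particular, these groups are linear. For $n\ge 7$ they give infinitely many commensurability classes of Anosov K\"ahler groups which are neither lattices nor cubulated. They include fundamental groups of ramified covers of a ball quotient along a totally geodesic divisor.
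\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of deciding which hyperbolic groups admit Anosov representations, in the sense of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}. Canary and Tsouvalas \cite{CT} began their study of this problem by observing how few examples were known beyond convex cocompact groups in rank one, notably those of Benoist \cite{Ben} and Kapovich \cite{Kap}. They proved that projective Anosov representations in dimensions 3 and 4 provide no new groups. Since then, Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} have shown that every cubulated hyperbolic group admits an Anosov representation, and further examples have been assembled from rank one lattices by free products and amalgams \cite{DT,DeyT}.

These methods do not reach one of the classical sources of negative curvature, the K\"ahler surfaces of Mostow and Siu \cite{MS} and their relatives. The fundamental groups of such surfaces are not lattices and are not cubulated. We show that infinitely many groups of this type are nevertheless Anosov.

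Let $\Gamma_n$ be the quotient of the mapping class group of the five-punctured sphere by the subgroup generated by the $n$th powers of all Dehn twists. It has a finite index subgroup isomorphic to $\pi_1(Z_n)$, where $Z_n$ is the smooth projective surface which Hirzebruch \cite{Hir} associated to the complete quadrilateral and the exponent $n$. The surface $Z_5$ is a ball quotient, and $\Gamma_5$ is commensurable to one of the lattices of Deligne and Mostow \cite{DM}. When $5$ divides $n>5$, the surface $Z_n$ is a cover of $Z_5$ ramified along a totally geodesic divisor.

\begin{theorem}\label{main}
If $n\ge 5$ is odd, then $\Gamma_n$ is hyperbolic and admits a faithful $P_1$-Anosov representation into $\PU(2,4)$. In particular, it admits a faithful projective Anosov representation into $\mathsf{SL}(36,\mathbb R)$.
\end{theorem}

Zheng \cite{Zhe} constructed negatively curved K\"ahler metrics on many of Hirzebruch's surfaces, and Dahmani, Hagen and Sisto \cite{DHS} proved that $\Gamma_n$ is hyperbolic for all multiples $n$ of a suitable constant. The new content of Theorem \ref{main} is the representation. To our knowledge, the following consequence, whose second half is Malcev's theorem, was not known for any $n\ge 7$.

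\begin{corollary}\label{linear}
If $n\ge 5$ is odd, then $\Gamma_n$ and $\pi_1(Z_n)$ are linear, and hence residually finite.
\end{corollary}

Standard invariants separate these groups from one another and from the familiar examples.

\begin{theorem}\label{new}
The groups $\Gamma_n$, with $n\ge 7$ odd, have virtual cohomological dimension $4$ and are pairwise incommensurable. No finite index subgroup of one of them
\begin{enumerate}
\item is isomorphic to a lattice in a rank one simple Lie group,
\item admits a Benoist representation,
\item is isomorphic to a discrete subgroup of some $\mathsf{PO}(m,1)$, or
\item acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex.
\end{enumerate}
\end{theorem}

Theorem \ref{main} rests on a criterion which holds in every dimension. Let $V$ be a complex vector space with a Hermitian form of signature $(p,q)$, where $p\ge 2$ is the positive index. The set $\mathbf H\subset\mathbb P(V)$ of negative lines carries an indefinite Hermitian metric of signature $(p,q-1)$. Suppose that a group $\Gamma$ acts faithfully, holomorphically, properly discontinuously and cocompactly on a connected complex manifold $\Sigma$ of dimension $p$, and let $\rho:\Gamma\to\PU(V)$ be a representation. A {\em spacelike uniformization} is a $\rho$-equivariant holomorphic immersion $f:\Sigma\to\mathbf H$ whose tangent spaces are positive definite and whose image spans $V$. We write $\II$ for its second fundamental form. A point of $\Sigma$ is {\em split} if it has orthonormal tangent vectors $\zeta,\zeta'$ with $\II(\zeta,\zeta)=\II(\zeta',\zeta')=0$.

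\begin{theorem}\label{criterion}
Let $f:\Sigma\to \mathbf H$ be a spacelike uniformization.
\begin{enumerate}
\item The map $f$ is a proper embedding, $\Sigma$ is diffeomorphic to $\mathbb R^{2p}$, and $\rho$ is a faithful quasi-isometric embedding.
\item If the split points form a discrete set, then $\Gamma$ is hyperbolic and $\rho$ is $P_1$-Anosov.
\end{enumerate}
\end{theorem}

No smallness of $\II$ is assumed, because a maximum principle supplies the bound that we need. To apply the criterion, we write down a rank six Higgs bundle on $Z_n$, check that it is stable and that its discriminant vanishes, and use Simpson's theorem \cite{Sim}.

Several ideas here have precedents. Spacelike submanifolds of real pseudo-hyperbolic spaces are closely tied to Anosov representations, see \cite{CTT,DGK,BK}, and our bound on $\II$ is an analogue of Ishihara's \cite{Ish}. Filip \cite{Fil} used gradient flows of Hodge norms to prove that certain variations of Hodge structure over curves have Anosov monodromy. See \cite{BDL,LZ} for recent Higgs bundle constructions of Anosov and undistorted surface groups. Deroin and Eyssidieux \cite{DE} used Hodge theory to relate level $5$ quantum representations to uniformizations of moduli spaces. Our Higgs bundle was found by computing the local exponents of the two-variable hypergeometric integrals which underlie Lawrence's braid group representations \cite{Law}, although the proof does not use these integrals.

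\medskip\noindent
{\bf Remark:} The construction requires $n$ to be odd. We also do not rule out that $\Gamma_n$ is isomorphic to a convex cocompact group of infinite covolume in a complex, quaternionic or octonionic hyperbolic space. Both points are taken up in Section \ref{questions}.

\section{Background}

\subsection{Anosov representations}
Fix a positive definite Hermitian norm on $V$. We represent elements of $\PU(V)$ by matrices in $\mathsf U(V)$ and write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. A representation $\rho:\Gamma\to\PU(V)$ of a hyperbolic group is {\em $P_1$-Anosov} if $\sigma_1(\rho(\gamma))/\sigma_2(\rho(\gamma))$ grows at least exponentially in the word length of $\gamma$. The group $\PU(V)$ acts faithfully, with determinant one, on the real vector space of Hermitian forms on $V$. The two largest singular values of this action are $\sigma_1^2$ and $\sigma_1\sigma_2$. So a faithful $P_1$-Anosov representation induces a faithful projective Anosov representation into $\mathsf{SL}((p+q)^2,\mathbb R)$.

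Suppose that $\rho$ is a discrete faithful representation of a group $\Gamma$. A {\em limit} of $\rho$ is a limit in $\mathrm{End}(V)$ of a sequence $\rho(\gamma_i)/\|\rho(\gamma_i)\|$, where the $\gamma_i$ are distinct. We use the following form of results of Bowditch and Kapovich--Leeb--Porti.

\begin{theorem}\label{BKLP}
{\rm (\cite{Bow}, \cite[Thm.\ 1.1]{KLP})}
Suppose that every limit of $\rho$ has rank one, and let $\Lambda\subset\mathbb P(V)$ be the set of images of limits. Assume that $\Lambda$ has at least three points, that distinct points of $\Lambda$ are never orthogonal, and that $\Gamma$ acts cocompactly on the space of distinct triples in $\Lambda$. Then $\Gamma$ is hyperbolic and $\rho$ is $P_1$-Anosov.
\end{theorem}

Indeed, $\Gamma$ acts as a non-elementary convergence group on its limit set $\Lambda$, so Bowditch's theorem shows that $\Gamma$ is hyperbolic with boundary $\Lambda$. Then $\rho(\Gamma)$ is asymptotically embedded in the sense of \cite{KLP}, which is equivalent to being Anosov.

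\subsection{Systems of Hodge bundles}
Let $Z$ be a smooth projective surface with an ample class $H$, and let $G$ be a finite group of automorphisms preserving $H$. We normalize the slope of a torsion-free sheaf by
$$\mu(F)=\frac{c_1(F)\cdot H}{\mathrm{rk}(F)\,H^2}.$$
A {\em system of Hodge bundles} is a graded holomorphic vector bundle $E=\bigoplus E^i$ with a holomorphic one-form $\theta$, taking values in maps $E^i\to E^{i+1}$, such that $\theta\wedge\theta=0$. It is {\em stable} if $\mu(F)<\mu(E)$ for each graded $\theta$-invariant subsheaf $F$ with $0<\mathrm{rk}(F)<\mathrm{rk}(E)$.

\begin{theorem}\label{Simpson}
{\rm (Simpson \cite[Thm.\ 1, Prop.\ 3.4, Sec.\ 8]{Sim})}
Let $(E,\theta)$ be a stable $G$-equivariant system of Hodge bundles on $Z$ such that
$$c_1(E)^2=2\,\mathrm{rk}(E)\,\ch_2(E).$$
Then $E$ has a $G$-invariant Hermitian metric, for which the $E^i$ are orthogonal, such that the connection $\nabla+\theta+\theta^*$ has scalar curvature. Here $\nabla$ is the Chern connection.
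\end{theorem}

In other words, this connection is projectively flat. It preserves the indefinite form obtained by changing the sign of the metric on the summands of even degree.

\subsection{Hirzebruch's surfaces}\label{hirz}
We refer to \cite{Hir} for the construction below. Let $Y=\overline{\mathcal M}_{0,5}$ be the del Pezzo surface of degree five. Its automorphism group is $S_5$, so it has no non-zero holomorphic vector fields. The class $-K_Y$ is ample and effective, and it generates the $S_5$-invariant part of $\mathrm{Pic}(Y)$. The complement of $\mathcal M_{0,5}$ is a union of ten smooth rational curves $C_e$ with $C_e^2=-1$ and $\sum C_e\sim-2K_Y$. Each meets three others, and the union has fifteen nodes. The Euler characteristic of $\mathcal M_{0,5}$ is $2$.

For $m\ge 2$, let $\pi:Z_m\to Y$ be the ramified cover with Galois group $H_1(\mathcal M_{0,5},\mathbb Z/m)\cong(\mathbb Z/m)^5$. The surface $Z_m$ is smooth. Let $D_e$ be the reduced preimage of $C_e$ and let $D=\sum D_e$. Near a smooth point of $D$ there are coordinates in which $\pi(t,v)=(t^m,v)$, and near a node there are coordinates in which $\pi(t,s)=(t^m,s^m)$. We call such coordinates {\em adapted}.

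Put $u=1/m$ and $H=\pi^*(-K_Y)$. Dividing all intersection numbers by the degree $m^5$, we have
\begin{equation}\label{numbers}
\begin{gathered}
H^2=5,\qquad D\equiv 2uH,\qquad D_e^2=-u^2,\\
K_{Z_m}\equiv(1-2u)H,\qquad c_2(Z_m)=2-10u+15u^2 .
\end{gathered}
\end{equation}
The last formula follows by adding the Euler characteristics of the strata.

Let $G_m$ be the finite group of all lifts to $Z_m$ of elements of $S_5$. The orbifold fundamental group of $\mathcal M_{0,5}/S_5$ is the mapping class group, and the meridians of the $C_e$ are the Dehn twists. Passing from $Z_m-D$ to $Z_m$ kills their $m$th powers. Therefore $\Gamma_m$ is the group of all lifts of elements of $G_m$ to the universal cover of $Z_m$.

\section{Spacelike uniformizations}

Let $f:\Sigma\to\mathbf H$ be a spacelike uniformization. We write $\langle\, ,\rangle$ for the form on $V$, which is linear in the first variable. At $y\in\Sigma$, let $L=f(y)$. The image of $df$ is $\Hom(L,V_+)$ for a positive definite $p$-plane $V_+\subset L^\perp$. Since $p$ is the positive index of $V$, the space $V_-=(L\oplus V_+)^\perp$ is negative definite. Let $(\, ,)$ be the positive definite form obtained by changing the sign of $\langle\, ,\rangle$ on $L\oplus V_-$, and let $|\cdot|$ be its norm. We give $T\Sigma=\Hom(L,V_+)$ the induced metric, which is complete by cocompactness.

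We recall the usual structure equations. The subbundles $L\subset L\oplus V_+$ of $\Sigma\times V$ are holomorphic, and we give $L$, $V_+$ and $V_-$ the holomorphic structures of the successive quotients. The trivial connection is $\nabla+\theta+\theta^*$, where $\nabla$ is the Chern connection of the three summands and $\theta$ is a holomorphic one-form mapping $L\to V_+\to V_-\to 0$. Flatness gives $\theta\wedge\theta=0$ and the curvature formula
\begin{equation}\label{curv}
F_\nabla(\zeta,\bar\zeta)=\theta_\zeta^*\theta_\zeta-\theta_\zeta\theta_\zeta^* .
\end{equation}
The second fundamental form is the holomorphic symmetric form
$$\II(\zeta,\zeta')=\II_\zeta\zeta'=\theta_\zeta\theta_{\zeta'}|_L,$$
with values in $N=\Hom(L,V_-)$.

Along a path with velocity $\zeta$, choose a $\nabla$-parallel unit section $\ell$ of $L$, and use it to identify $T\Sigma$ with $V_+$ and $N$ with $V_-$. If $a$ and $b$ are sections of $V_+$ and $V_-$, then the ordinary derivatives in $V$ are
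\begin{equation}\label{frame}
\dot\ell=\zeta,\qquad \dot a=\nabla a+(a,\zeta)\ell+\II_\zeta a,\qquad \dot b=\nabla b+\II_\zeta^*b .
\end{equation}

The first part of Theorem \ref{criterion} follows from a Morse theory argument.

\begin{proposition}\label{morse}
Every negative definite $q$-plane $W\subset V$ contains $f(x)$ for exactly one $x\in\Sigma$. If $y\in\Sigma$, $\ell\in f(y)$ is a unit vector and $\ell^+$ is its orthogonal projection to $W^\perp$, then
$$\langle\ell^+,\ell^+\rangle\ge\sinh^2 d(x,y).$$
Moreover, $\Sigma$ is diffeomorphic to $\mathbb R^{2p}$.
\end{proposition}

\begin{proof}
Let $\psi(y)=\langle\ell^+,\ell^+\rangle\ge 0$. By \eqref{frame}, $d\psi(\zeta)=2\re\langle\zeta,\ell^+\rangle$, so $\grad\,\psi$ is twice the $V_+$-component of $\ell^+$. Since $\langle\ell^+,\ell\rangle=\psi$, the $L$-component of $\ell^+$ has norm $\psi$. Since $V_-$ is negative definite and $\langle\ell^+,\ell^+\rangle=\psi$, the $V_+$-component has squared norm at least $\psi+\psi^2$. Thus
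$$|\grad\,\psi|^2\ge 4\psi(1+\psi).$$
So the only critical points of $\psi$ are its zeros, which are the points with $f(y)\subset W$. They are non-degenerate minima, because $V_+\cap W=\{0\}$.

Away from these points, $r=\mathrm{arsinh}\sqrt\psi$ satisfies $|\grad\, r|\ge 1$. The descending gradient line from $y$ therefore has length at most $r(y)$, and by completeness it converges to a zero of $\psi$. The basins of the zeros are disjoint open sets which cover the connected manifold $\Sigma$. Hence there is exactly one zero $x$, and $d(x,y)\le r(y)$ for all $y$. Finally, $\Sigma$ is the stable manifold of $x$, so it is diffeomorphic to $\mathbb R^{2p}$.
\end{proof}

Every negative definite subspace lies in a negative definite $q$-plane. Hence $f$ is injective, and
\begin{equation}\label{nonorth}
f(x)\ \text{and}\ f(y)\ \text{are never orthogonal.}
\end{equation}
The inequality in Proposition \ref{morse} shows that $f$ is proper. If $\rho(\gamma)$ is trivial, then injectivity of $f$ forces $\gamma$ to act trivially on $\Sigma$, so $\rho$ is faithful. Taking $y=\gamma x$ in the inequality gives $\|\rho(\gamma)\|\ge c\sinh d(x,\gamma x)$ for some $c>0$. By the \v{S}varc--Milnor lemma, $\rho$ is a quasi-isometric embedding. This proves Theorem \ref{criterion}(1).

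We next bound the second fundamental form.

\begin{proposition}\label{bound}
For all tangent vectors $\zeta,\zeta'$ at a point $y$, we have $|\II(\zeta,\zeta')|\le|\zeta||\zeta'|$. If equality holds for an orthonormal pair, then $y$ is split.
\end{proposition}

\begin{proof}
By cocompactness, $|\II(\zeta,\zeta)|^2$ attains a maximum $M$ on the unit tangent bundle, say at a vector $\zeta$ based at $y$. We claim that $M\le 1$, and may assume that $M>0$. Extend $\zeta$ to a local holomorphic vector field $X$ with $\nabla X=0$ at $y$, and put $s=\II(X,X)$. The function $\log|s|^2-2\log|X|^2$ has a local maximum at $y$.

A non-vanishing holomorphic section $s$ of a Hermitian bundle with curvature $F$ satisfies
$$\partial_\zeta\partial_{\bar\zeta}\log|s|^2\ge-\frac{(F(\zeta,\bar\zeta)s,s)}{|s|^2},$$
with equality where $\nabla s=0$. By \eqref{curv}, the curvature of $L$ in the direction $\zeta$ is $1$. Applying \eqref{curv} to $T\Sigma=\Hom(L,V_+)$ and $N=\Hom(L,V_-)$, we obtain at $y$
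$$(F(\zeta,\bar\zeta)X,X)=M-2,\qquad
\frac{(F(\zeta,\bar\zeta)s,s)}{|s|^2}=-\frac{|\II_\zeta^*s|^2}{|s|^2}-1\le -M-1.$$
The last step uses $|\II_\zeta^*s|\ge|(s,\II_\zeta\zeta)|=|s|^2=M$. At a local maximum we must therefore have $0\ge(M+1)+2(M-2)$, which proves the claim.

Now let $\zeta,\zeta'$ be any unit vectors at a point and put $\zeta_t=\zeta+e^{it}\zeta'$. The average over $t$ of $e^{-it}\II(\zeta_t,\zeta_t)$ is $2\II(\zeta,\zeta')$, and the average of $|\zeta_t|^2$ is $2$. So $|\II(\zeta,\zeta')|\le 1$. If $\zeta\perp\zeta'$, then averaging $|\II(\zeta_t,\zeta_t)|^2\le 4$ gives
$$|\II(\zeta,\zeta)|^2+4|\II(\zeta,\zeta')|^2+|\II(\zeta',\zeta')|^2\le 4,$$
which proves the second assertion.
\end{proof}

\section{The Anosov property}

We keep the notation of the previous section. Let $\mathcal K$ be the set of null lines in $V$ which are not orthogonal to any line $f(y)$. We use the same symbol for a null line and for a vector spanning it.

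\begin{lemma}\label{K}
The set $\mathcal K$ is compact and $\Gamma$-invariant. It contains every accumulation point of $f(\Sigma)$ outside $f(\Sigma)$.
\end{lemma}

\begin{proof}
Invariance is clear. Each non-zero $v\in V$ defines a holomorphic section $\langle\,\cdot\,,v\rangle$ of $L^*$, which is not identically zero since $f(\Sigma)$ spans $V$. By Hurwitz's theorem, the lines for which this section has no zeros form a closed subset of $\mathbb P(V)$. So $\mathcal K$ is closed. By \eqref{nonorth}, this closed subset also contains the closure of $f(\Sigma)$. Since $f$ is proper, the points of the closure which lie outside $f(\Sigma)$ are null.
\end{proof}

Given $\xi\in\mathcal K$ and $y\in\Sigma$, we may write
$$\xi=\varphi\,(\ell+a+b),\qquad \varphi\ne 0,\quad a\in V_+,\quad b\in V_- .$$
Regarded as elements of $T_y\Sigma$ and $N_y$, the vectors $a$ and $b$ depend only on $y$ and the line $\xi$, and they do so continuously. Since $\xi$ is null, $|a|^2=1+|b|^2$. Since $\xi$ is constant, \eqref{frame} gives
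\begin{equation}\label{ode}
\dot\varphi=-(a,\zeta)\varphi,\qquad
\nabla_\zeta a=(a,\zeta)a-\zeta-\II_\zeta^*b,\qquad
\nabla_\zeta b=(a,\zeta)b-\II_\zeta a .
\end{equation}
In particular, $\grad\log|\varphi|=-a$.

\begin{lemma}\label{gradient}
We always have $|b|\le 1$, and hence $1\le|a|\le\sqrt2$.
\end{lemma}

\begin{proof}
The function $|b|$ attains its maximum on $\Sigma\times\mathcal K$, on which $\Gamma$ acts cocompactly. At a maximum, differentiate $\frac12|b|^2$ in the direction $\zeta=a$. By \eqref{ode} and Proposition \ref{bound},
$$0=|a|^2|b|^2-\re(\II(a,a),b)\ge|a|^2\,|b|\,(|b|-1).\qedhere$$
\end{proof}

The following proposition is the only place where the hypothesis on split points is used.

\begin{proposition}\label{transverse}
If the split points form a discrete set, then distinct elements of $\mathcal K$ are never orthogonal.
\end{proposition}

\begin{proof}
Suppose that $\xi,\xi'\in\mathcal K$ are orthogonal, and write $\xi'=\varphi'(\ell+a'+b')$. Orthogonality means that $(a,a')=1+(b,b')$. Put
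$$v=a-a',\qquad w=b-b',\qquad h=\tfrac12(a+a').$$
Combining orthogonality with $|a|^2=1+|b|^2$ and $|a'|^2=1+|b'|^2$, we find
$$|v|=|w|,\qquad |h|^2=1+\tfrac14|b+b'|^2\ge 1 .$$
So $v$ vanishes only if $\xi=\xi'$. By \eqref{ode},
$$\nabla_\zeta v=(h,\zeta)v+(v,\zeta)h-\II_\zeta^*w .$$
By Proposition \ref{bound}, the derivative of $\frac12|v|^2$ in the direction $h$ is therefore
\begin{equation}\label{mono}
|h|^2|v|^2+|(v,h)|^2-\re(w,\II(h,v))\ \ge\ |h|\,(|h|-1)\,|v|^2\ \ge\ 0 .
\end{equation}

The triples $(y,\xi,\xi')$ with $\xi\perp\xi'$ form a closed invariant subset of $\Sigma\times\mathcal K\times\mathcal K$, so $|v|$ attains a maximum on this subset. If the proposition fails, the maximum is positive. Fix a maximizing triple and follow the integral curve of the vector field $h$ forward from $y$. The curve is not constant, since $|h|\ge1$. Along it $|v|$ cannot decrease, by \eqref{mono}, and cannot increase, by maximality. So the left side of \eqref{mono} vanishes along the curve. This forces
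$$|h|=1,\qquad (v,h)=0,\qquad |\II(h,v)|=|v| .$$
By Proposition \ref{bound}, every point of the curve is split, which is a contradiction.
\end{proof}

We can now finish the proof of the criterion.

\medskip\noindent
{\bf Theorem \ref{criterion}(2):} {\em If the split points of a spacelike uniformization form a discrete set, then $\Gamma$ is hyperbolic and $\rho$ is $P_1$-Anosov.}

\begin{proof}
We verify the hypotheses of Theorem \ref{BKLP}. Let $A=\lim\rho(\gamma_i)/\|\rho(\gamma_i)\|$ be a limit of $\rho$. Since $\|\rho(\gamma_i)\|\to\infty$, the image of $A$ is totally isotropic. It is spanned by the non-zero lines $A(f(y))=\lim f(\gamma_iy)$. These lie in $\mathcal K$, by Lemma \ref{K}, and they are mutually orthogonal. By Proposition \ref{transverse}, they coincide. So $A$ has rank one, and the set $\Lambda$ of images of limits lies in $\mathcal K$. In particular, distinct points of $\Lambda$ are not orthogonal.

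The adjoint of $A$ with respect to $\langle\, ,\rangle$ is a multiple of a limit of $\rho$, obtained from the sequence $\gamma_i^{-1}$. Hence $\ker A=\eta^\perp$ for some $\eta\in\Lambda$, and so $\ker A$ contains no line $f(y)$. By cocompactness, it follows that the closure of $f(\Sigma)$ is $f(\Sigma)\cup\Lambda$.

We claim that $\Lambda$ spans $V$, so that it has at least three points. Let $v$ be orthogonal to $\Lambda$, and let $\ell_0$ span a line of $f(\Sigma)$. By \eqref{nonorth} and the definition of $\mathcal K$, the function $\langle\,\cdot\,,v\rangle/\langle\,\cdot\,,\ell_0\rangle$ is continuous on the compact set $f(\Sigma)\cup\Lambda$. It is holomorphic on $f(\Sigma)$ and vanishes on $\Lambda$. By the maximum principle it vanishes identically, so $v=0$.

It remains to prove cocompactness on triples. Let $\xi_1,\xi_2,\xi_3\in\Lambda$ be distinct, write $\xi_i=\varphi_i(\ell+a_i+b_i)$, and consider the function
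$$g=\log|\varphi_1\varphi_2\varphi_3|$$
on $\Sigma$. By Lemma \ref{gradient},
$$4|\varphi_j\varphi_k|\ge|\langle\xi_j,\xi_k\rangle|>0\qquad\text{for } j\ne k.$$
Suppose that $f(y)$ converges to $\eta\in\Lambda$, and choose $i$ with $\xi_i\ne\eta$. The unit vectors $\ell\in f(y)$ are unbounded in $V$ and $\langle\xi_i,\eta\rangle\ne0$, so $|\varphi_i|=|\langle\xi_i,\ell\rangle|\to\infty$. Thus $g\to+\infty$. It follows that $g$ has a minimum, at which $a_1+a_2+a_3=0$.

Let $\mathcal B$ be the set of all $(y,\xi_1,\xi_2,\xi_3)\in\Sigma\times\Lambda^3$ with $a_1+a_2+a_3=0$. It is closed and invariant, so $\mathcal B/\Gamma$ is compact. The three lines in an element of $\mathcal B$ are distinct. Indeed, $\xi_1=\xi_2$ would give $|a_3|=2|a_1|\ge 2$, contradicting Lemma \ref{gradient}. So $\mathcal B$ maps continuously and equivariantly to the space of distinct triples, and we have just shown that this map is onto.
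\end{proof}

\section{Uniformizing Hirzebruch's surfaces}

We begin with a semistability lemma on $Z_m$. Given an integer $0\le i<m$, put $\beta=i/m$, and let $T_\beta$ be the kernel of the natural map
$$\pi^*TY\longrightarrow\bigoplus_e\pi^*\mathcal O(C_e)|_{(m-i)D_e}$$
which takes the normal component of a vector along $C_e$. In adapted coordinates, $T_\beta$ has basis $t^{1-i}\partial_t,\ \partial_v$ at smooth points of $D$, and $t^{1-i}\partial_t,\ s^{1-i}\partial_s$ at nodes. In particular, $T_{1/m}=TZ_m$.

\begin{lemma}\label{semistable}
The bundle $T_\beta$ is semistable with respect to $H$, of slope $\beta-\frac12$.
\end{lemma}

\begin{proof}
By \eqref{numbers}, $c_1(T_\beta)=H-(m-i)D\equiv(2\beta-1)H$. If $T_\beta$ is not semistable, its maximal destabilizing subsheaf $A$ has rank one and slope greater than $-\frac12$. By uniqueness, $A$ is $G_m$-invariant. By Galois descent, its generic fibre is pulled back from that of a saturated, $S_5$-invariant line subsheaf $B\subset TY$. Then $A\subset\pi^*B$, and $B\cong\mathcal O(cK_Y)$ for an integer $c$. Since $-K_Y$ is effective and $H^0(Y,TY)=0$, we have $c\ge1$. So $\mu(A)\le\mu(\pi^*B)=-c\le-1$, a contradiction.
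\end{proof}

From now on, $n\ge5$ is odd, and we put
$$Z=Z_n,\qquad T=TZ,\qquad u=\frac1n,\qquad j=\frac{n-1}2,\qquad k=j-2\ge 0 .$$
Let $N\supset\Sym^2T$ be the locally free sheaf which equals $\Sym^2T$ away from $D$ and has, in adapted coordinates, the bases
$$t^{-k}\partial_t^2,\quad\partial_t\partial_v,\quad\partial_v^2
\qquad\text{and}\qquad
t^{-k}\partial_t^2,\quad\partial_t\partial_s,\quad s^{-k}\partial_s^2$$
at smooth points and at nodes of $D$ respectively. A change of adapted coordinates multiplies $\partial_t$ by a unit and adds a vector field divisible by $t^{n-1}$. Since $k\le n-1$, the sheaf $N$ is well defined and $G_n$-equivariant.

Define a system of Hodge bundles of rank six by
$$E=\mathcal O\oplus T\oplus N,\qquad\theta_\zeta(1)=\zeta,\qquad\theta_\zeta(\zeta')=\zeta\zeta'\in\Sym^2T\subset N,\qquad\theta_\zeta(N)=0 .$$
The product is symmetric, so $\theta\wedge\theta=0$. The value of $k$ is dictated by the next computation.

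\begin{lemma}\label{chern}
We have $c_1(E)\equiv-3(1-u)H$ and $c_1(E)^2=12\,\ch_2(E)$.
\end{lemma}

\begin{proof}
The quotient $N/\Sym^2T$ is a direct sum of sheaves $Q_e$ supported on the $D_e$. Along $D_e$, the vector $\partial_t$ spans a line bundle isomorphic to the normal bundle $\mathcal O_{D_e}(D_e)$. So filtering $Q_e$ by the order of the pole gives the quotients $\mathcal O_{D_e}((2+i)D_e)$, for $1\le i\le k$. Their Chern characters telescope, and
$$\ch(E)=1+\ch(T)+\ch(\Sym^2T)+\sum_e\left(\exp(jD_e)-\exp(2D_e)\right).$$
Write $K=K_Z$. In degree one, \eqref{numbers} gives
$$c_1(E)=-4K+kD\equiv\big({-4}(1-2u)+(1-5u)\big)H=-3(1-u)H .$$
In degree two,
$$\ch_2(T)=\tfrac12K^2-c_2(Z),\qquad\ch_2(\Sym^2T)=\tfrac52K^2-4c_2(Z).$$
With the normalization of \eqref{numbers}, and using $ju=\frac12(1-u)$, we obtain
\begin{align*}
\ch_2(E)&=3K^2-5c_2(Z)+\tfrac12(j^2-4)\sum_eD_e^2\\
&=15(1-2u)^2-5(2-10u+15u^2)-\tfrac54(1-u)^2+20u^2\\
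&=\tfrac{15}4(1-u)^2 .
\end{align*}
On the other hand, $c_1(E)^2=45(1-u)^2$.
\end{proof}

\begin{lemma}\label{stable}
The system $(E,\theta)$ is stable.
\end{lemma}

\begin{proof}
By Lemma \ref{chern}, $\mu(E)=-\frac12(1-u)$. By Lemma \ref{semistable}, every non-zero subsheaf of $T$ has slope at most
$$u-\tfrac12=\mu(E)+\tfrac u2 .$$

To bound subsheaves of $N$, we pull back by the finite map $Z_{2n}\to Z_n$, which preserves normalized slopes. In adapted coordinates it is given by $t=\tau^2$. Up to constants, the basis of $N$ at a smooth point of $D$ pulls back to
$$\tau^{-2j}(\tau\partial_\tau)^2,\qquad\tau^{-2}(\tau\partial_\tau)\partial_v,\qquad\partial_v^2 .$$
Since $j\ge2$, the pullback of $N$ lies in $\Sym^2T_\beta$, where $\beta=\frac j{2n}=\frac14(1-u)$. Symmetric powers of semistable bundles are semistable in characteristic zero. So Lemma \ref{semistable} shows that every non-zero subsheaf of $N$ has slope at most
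$$2\beta-1=\mu(E)-u .$$

Let $F=F^0\oplus F^1\oplus F^2$ be a graded $\theta$-invariant subsheaf with $0<\mathrm{rk}(F)<6$, and let $r_i=\mathrm{rk}(F^i)$. Then $r_0=0$, since $E^0$ generates $E$ under $\theta$ away from $D$. The sheaf $F^2$ contains the product $T\cdot F^1$, so $r_2\ge r_1$ and $r_2\ge1$. Therefore
$$\mathrm{rk}(F)\,\big(\mu(F)-\mu(E)\big)\le\tfrac u2\,r_1-u\,r_2<0 .\qedhere$$
\end{proof}

We now assemble the proof of the main result.

\medskip\noindent
{\bf Theorem \ref{main}:} {\em If $n\ge 5$ is odd, then $\Gamma_n$ is hyperbolic and admits a faithful $P_1$-Anosov representation into $\PU(2,4)$. In particular, it admits a faithful projective Anosov representation into $\mathsf{SL}(36,\mathbb R)$.}

\begin{proof}
By Lemmas \ref{chern} and \ref{stable} and Theorem \ref{Simpson}, $E$ has a $G_n$-invariant projectively flat connection $\nabla+\theta+\theta^*$. It preserves a Hermitian form which is positive on $T$ and negative on $\mathcal O\oplus N$, hence of signature $(2,4)$. Let $\Sigma$ be the universal cover of $Z$. Parallel transport identifies the pullback of $\mathbb P(E)$ with $\Sigma\times\mathbb P(V)$, where $V$ has signature $(2,4)$. By Section \ref{hirz}, we obtain a representation $\rho_n:\Gamma_n\to\PU(V)$. The line subbundle $E^0=\mathcal O$ defines a $\rho_n$-equivariant map $f:\Sigma\to\mathbf H$.

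The $(0,1)$-part $\bar\partial+\theta^*$ of the connection preserves $E^0$, so $f$ is holomorphic. Its derivative is $\theta|_{E^0}$, which is an isomorphism from $T$ to $\Hom(E^0,E^1)$. So $f$ is an immersion with positive definite tangent spaces, and its second fundamental form is the inclusion of sheaves $\Sym^2T\to N$. This inclusion is an isomorphism away from $D$. A subspace of $V$ containing the image of $f$ must contain $L\oplus V_+$ and the image of $\II$ at each point, so $f(\Sigma)$ spans $V$. Thus $f$ is a spacelike uniformization.

At a split point, the linear map $\II:\Sym^2T\to N$ has a kernel of dimension at least two. Its kernel is trivial away from $D$ and lies in the span of $\partial_t^2$ at smooth points of $D$. So all split points lie over nodes of $D$, and they form a discrete set. Theorem \ref{criterion} shows that $\Gamma_n$ is hyperbolic and that $\rho_n$ is faithful and $P_1$-Anosov. The last assertion follows by letting $\PU(2,4)$ act on Hermitian forms.
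\end{proof}

\section{Topological properties of the groups}

We conclude by comparing $\Gamma_n$ with other classes of Anosov groups.

\medskip\noindent
{\em Proof of Theorem \ref{new}:}
By Theorem \ref{criterion}(1), $Z_n$ is a closed aspherical $4$-manifold, so $\Gamma_n$ has virtual cohomological dimension $4$. By \eqref{numbers} and the signature theorem,
$$\frac{\mathrm{sign}(Z_n)}{\chi(Z_n)}=\frac{K^2-2c_2}{3c_2}=\frac{n^2-10}{3(2n^2-10n+15)} .$$
For $n\ge5$, this ratio decreases strictly from $\frac13$ towards $\frac16$. Its absolute value is unchanged by finite covers and by homotopy equivalences. Hence the groups $\Gamma_n$ are pairwise incommensurable.

In each of the remaining assertions we may pass to a further finite index subgroup. So we may assume that the subgroup in question is $\pi_1(Z')$ for a finite cover $Z'$ of $Z_n$.

(1) A non-uniform lattice in a rank one group is virtually free or contains $\mathbb Z^2$. A uniform lattice of cohomological dimension $4$ acts cocompactly on real hyperbolic $4$-space or on the complex hyperbolic plane. The ratio above is then $0$ or $\pm\frac13$, which is impossible for $n\ge7$.

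(2) A Benoist representation would make $Z'$ homotopy equivalent to a closed convex real projective $4$-manifold. The tangent bundle of such a manifold is stably flat. So its rational Pontryagin classes vanish, and its signature is zero.

(3) Suppose that $\pi_1(Z')$ is a discrete subgroup of $\mathsf{PO}(m,1)$. It is non-elementary, so Corlette's theorem \cite{Cor} gives a harmonic homotopy equivalence $Z'\to\mathbb H^m/\pi_1(Z')$. By a theorem of Sampson \cite{Sam}, a harmonic map from a compact K\"ahler manifold to a real hyperbolic manifold has rank at most two. Such a map is zero on $H^4(\,\cdot\,,\mathbb R)$, which is a contradiction.

(4) Delzant and Py \cite{DP} proved that a K\"ahler group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually a product of surface groups and a free abelian group. No such product is hyperbolic of cohomological dimension $4$.
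\qed

\section{Examples and Questions}\label{questions}

The hypothesis on split points in Theorem \ref{criterion} cannot be dropped. The Segre embedding of the bidisc in $\mathbb P(\mathbb C^{1,1}\otimes\mathbb C^{1,1})$ is a spacelike uniformization for a product of two surface groups. Every point is split, and the group is not hyperbolic. In our examples the split points lie over the nodes of $D$, which are fixed by pairs of commuting Dehn twists.

When $n=5$, we have $N=\Sym^2T$, and $E$ is the symmetric square of the system $\mathcal O\oplus T$ which uniformizes the ball quotient $Z_5$. For general odd $n$, one can read off the eigenvalues of a Dehn twist from its action on the fibre of $E$ at a smooth point of $D$. Up to a common scalar they are
$$1,\quad1,\quad1,\quad\omega,\quad\omega,\quad\omega^{(n-1)/2},$$
where $\omega$ is a primitive $n$th root of unity. We expect that $\rho_n$ is a specialization of Lawrence's representation, but have not proved this. The last exponent shows why the construction needs $n$ to be odd.

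\medskip\noindent
{\bf Question 1:} {\em Does $\Gamma_n$ admit an Anosov representation for every even $n\ge6$?}

\medskip

Theorem \ref{new} excludes lattices and real hyperbolic groups. It leaves open one comparison with the rank one examples discussed in \cite{CT}.

\medskip\noindent
{\bf Question 2:} {\em For odd $n\ge7$, can a finite index subgroup of $\Gamma_n$ be isomorphic to a convex cocompact subgroup of a rank one Lie group?}

\medskip

Theorem \ref{criterion} applies in all dimensions, while our Higgs bundle depends on the numerical identity in Lemma \ref{chern}.

\medskip\noindent
{\bf Question 3:} {\em Which ramified covers of ball quotients along totally geodesic divisors admit spacelike uniformizations? Are there examples of arbitrarily large dimension which are not ball quotients?}

\end{document}
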